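\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}

\title{The Poisson Boundary of Diagram Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We identify the Poisson boundary of every random walk with finite first moment on every finitely generated subgroup of a diagram group. It is the infinite diagram formed by the cells which are eventually never cancelled. This follows from a theorem on $CAT(0)$ cubical complexes whose dimension may grow linearly with the distance to an orbit. The action may fix points at infinity, the measure may be degenerate, and the walk need not converge. For the same groups, the asymptotic entropy is continuous on the symmetric measures supported in a given finite set, and the Liouville property does not depend on the generating set.
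\end{abstract}

\section{Introduction}

This chapter states the results and introduces the complexes to which they apply.

\subsection{History and Results}

Let $\mu$ be a probability measure on a countable group $G$, and let $w_n=g_1\cdots g_n$ be the random walk with independent increments of law $\mu$. Its Poisson boundary is the probability space which represents the bounded harmonic functions. The identification problem asks for a concrete model of this space. A candidate is often easy to find, and the difficulty is to show that it misses nothing. The standard tools are the entropy theory of Kaimanovich and Vershik \cite{KV} and Kaimanovich's conditional entropy, ray and strip criteria \cite{K00}.

For groups acting on finite-dimensional $CAT(0)$ cubical complexes, under properness and non-elementarity assumptions, the answer is the Roller boundary. This is due to Nevo and Sageev \cite{NS} and to Fern\'os \cite{Fe}; see also \cite{FLM}. Their proofs use the polynomial growth of intervals.

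The diagram groups of Guba and Sapir \cite{GS} act freely on Farley's $CAT(0)$ cubical complexes \cite{F03}, but these results do not apply to them in general. The complexes can be infinite dimensional, their intervals can grow exponentially, and the group can fix points at infinity. The class contains free groups, many right-angled Artin groups, iterated wreath products with $\Z$, and Thompson's group $F$. Kaimanovich \cite{K17} proved that non-degenerate finitely supported walks on $F$ have a non-trivial boundary, and left its full identification open. For Thompson's group $T$, the circle is known to be too small \cite{GKS}. The boundary of the walk induced by $F$ on a single orbit in the interval is studied in \cite{Mo}.

We solve the identification problem, under a first moment condition, for all finitely generated diagram groups and all their finitely generated subgroups. Let $G$ act by automorphisms on a $CAT(0)$ cubical complex $X$, with combinatorial distance $d$ and base vertex $o$. We call the action \emph{tame} if there is $K\geq2$ such that:
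\begin{itemize}
\item[(A)] for each integer $r\geq0$, at most $K^{r+1}$ elements $g\in G$ satisfy $d(o,go)\leq r$;
\item[(B)] every cube containing a vertex $x$ has dimension at most $K(d(x,Go)+1)$.
\end{itemize}
Write $W(x)$ for the set of hyperplanes separating $o$ from $x$. The \emph{limit set} of a sample path is
$$\Delta=\{J : J\in W(w_no)\text{ for all large }n\}.$$

\noindent\textbf{Theorem 1.} \emph{Suppose that the action is tame, and let $\mu$ be any probability measure on $G$ with $\sum_g\mu(g)d(o,go)<\infty$. Then $\Delta$ generates the tail $\sigma$-algebra of the walk, up to null sets. In particular, the space of limit sets, with the law of $\Delta$, is the Poisson boundary of $(G,\mu)$.}

\medskip

Nothing is assumed about the support of $\mu$, and some hyperplanes may be crossed infinitely often. When the walk converges in the Roller compactification, $\Delta$ is its limit.

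\medskip

\noindent\textbf{Corollary 1.} \emph{Every finitely generated subgroup $G$ of a diagram group or of Thompson's group $T$ has a tame action. Theorem 1 therefore describes the Poisson boundary of every measure on $G$ with finite first moment in the word metric. For a subgroup of a diagram group, the boundary point is the union of the finite diagrams which are prefixes of the reduced diagram of $w_n$ for all large $n$.}

\medskip

The proof is quantitative. Write $\HH$ for Shannon entropy and $h(\mu)=\lim\HH(w_n)/n$ for the asymptotic entropy. The continuity of $h$ on measures with a fixed finite support is a well-known problem. It is known for hyperbolic groups \cite{EK} and for classes of wreath products \cite{Si}. Our estimate gives it for symmetric measures on all the groups above.

\medskip

\noindent\textbf{Theorem 2.} \emph{Suppose that $G$ has a tame action, and let $S\subseteq G$ be finite. Then $h$ is continuous on the set of all symmetric probability measures supported in $S$.}

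\medskip

A measure is called Liouville if its boundary is trivial. The stability problem asks whether this depends on the choice of a symmetric generating measure. In our setting it does not.

\medskip

\noindent\textbf{Corollary 2.} \emph{Let $G$ be a finitely generated group with a tame action. Among the symmetric measures with generating support and finite second moment, either all are Liouville or none is.}

\medskip

Condition (A) cannot be weakened to metric properness, as the Appendix shows in dimension six. It also fails for Thompson's group $V$ on its usual complex, so we make no claim about $V$.

\medskip

\noindent\textbf{Overview.} By time $n$, all but $o(n)$ of the hyperplanes in $W(w_no)$ belong to $\Delta$. We must recognize them inside $\Delta$ with $o(n)$ bits. They form the set $W(y)$ of a vertex $y$ close to the orbit, and the hyperplanes of $\Delta$ which could be crossed next span a cube at $y$. By (B) there are only $o(n)$ of these. So if we rebuild $y$ by asking about one hyperplane of $\Delta$ at a time, almost every answer is ``yes''.

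The rest of this chapter sets up these questions and proves that Farley's actions are tame. Chapter 2 contains the counting, and Chapter 3 the probability. We use the basic theory of hyperplanes and medians \cite{Sa,Ch}. The strategy of recovering $w_n$ from a limit configuration and a little extra information follows work on wreath products, especially that of Frisch and Silva \cite{FS}, after Erschler \cite{Er} and Lyons and Peres \cite{LP}. There the trajectory in the base group is used to locate the relevant lamps. Here there is no base group, and the cubes do this work.

\subsection{Notation}

A hyperplane is \emph{adjacent} to a vertex if it is dual to an edge at that vertex. Distinct edges at a vertex have distinct hyperplanes. We use three standard facts, valid in any dimension.
\begin{itemize}
\item[(C1)] The hyperplanes separating $x$ from $y$ form the set $W(x)\triangle W(y)$. A combinatorial geodesic from $x$ to $y$ crosses each of them once and crosses no other.
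\item[(C2)] The median $m$ of $x,y,z$ is the vertex for which $W(m)$ consists of the hyperplanes lying in at least two of $W(x),W(y),W(z)$. Taking $z=o$, we see that $W(x)\cap W(y)$ is the set $W(m)$ of a vertex.
\item[(C3)] The edges at $y$ whose hyperplanes separate $y$ from a given vertex span a cube \cite{NR}.
\end{itemize}

By (A), the group $G$ is countable. Hence so is the $G$-invariant set $\mathcal J$ of hyperplanes which separate two points of $Go$. We put
$$x_n=w_no,\qquad L=\E\,d(o,x_1),\qquad C_n=W(x_{n-1})\triangle W(x_n)=w_{n-1}W(g_no),$$
where $w_0$ is the identity. The hyperplanes of $C_n$ are \emph{crossed at step $n$}. The limit set $\Delta$ is a random subset of $\mathcal J$.

Logarithms are natural. A random variable $Z$ with values in $\{0,1,2,\dots\}$ satisfies
\begin{equation}\label{geom}
\HH(Z)\leq1+\log(1+\E Z),
\end{equation}
because the geometric law maximizes entropy for a given mean. In particular, (A) and $L<\infty$ give $\HH(g_1)\leq\HH(d(o,x_1))+(L+1)\log K<\infty$.

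\subsection{The Model}

Let $\mathcal P=\langle\Sigma\mid\mathcal R\rangle$ be a semigroup presentation. Each relation is a pair of distinct non-empty words, and no relation is listed together with its reverse. The \emph{Squier complex} has the non-empty words as vertices. An edge replaces one occurrence of a side of a relation by the other side. Edges at a vertex span a cube when their occurrences are pairwise disjoint. The \emph{diagram group} $\mathcal D(\mathcal P,u)$ is the fundamental group of this complex at the word $u$ \cite{GS}.

Farley \cite{F03} proved that the universal cover $X$ of the component of $u$ is a $CAT(0)$ cubical complex. The diagram group acts on it freely. The vertices of $X$ are the reduced diagrams with top label $u$, and $o$ is the diagram without cells. The set $W(x)$ corresponds to the cells of $x$, and $W(x)\subseteq W(y)$ exactly when $x$ is a prefix of $y$ \cite{F03,AGS}.

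The group $T$ acts with finite vertex stabilizers on a similar $CAT(0)$ cubical complex \cite{F05}. There a vertex carries a cyclic sequence of wires. An edge either splits one wire or merges two consecutive wires, and operations on disjoint sets of wires span cubes.

\subsection{Remarks}

We describe vertices by binary words. The procedure is modelled on the usual exploration of a percolation cluster.

\begin{definition}
Let $D$ be a countable set of hyperplanes with a fixed enumeration, and let $z$ be a vertex with $W(z)\subseteq D$. Start at $y=o$ and repeat the following step. Ask about the first hyperplane $J\in D$ which is adjacent to $y$ and has not been asked about before.
\begin{itemize}
\item If $J\in W(z)$, write $1$ and move $y$ across $J$.
\item Otherwise, write $0$ and leave $y$ in place.
\end{itemize}
Stop when there is no such $J$. The word written is the \emph{code of $z$ in $D$}.
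\end{definition}

\begin{lemma}\label{code}
If the code is finite, then the procedure stops at $y=z$. The code then contains exactly $d(o,z)$ ones, and together with $D$ it determines $z$.
\end{lemma}

\begin{proof}
At every stage, $W(y)$ is the set of hyperplanes which have received the answer $1$. Thus $W(y)\subseteq W(z)$. If $y\neq z$, the first edge of a geodesic from $y$ to $z$ is dual to a hyperplane of $W(z)\setminus W(y)$. This hyperplane has not been asked about, so the procedure continues. Finally, one can replay the procedure knowing only $D$ and the answers.
\end{proof}

\begin{lemma}\label{tame}
Suppose that $o$ has finite stabilizer and finite valence $v$. Suppose also that for any two neighboring vertices $x,y$, at most $c$ hyperplanes are adjacent to $y$ but not to $x$. Then the action is tame.
\end{lemma}

\begin{proof}
The valence of a vertex $x$ is at most $v+c\,d(x,Go)$. This gives (B), and shows that $X$ is countable. Let $D$ be the set of all hyperplanes, and let $d(o,z)\leq r$. The procedure makes at most $r$ moves, and each move makes at most $c$ new hyperplanes adjacent to the current vertex. So the code of $z$ has length at most $v+cr$. By Lemma \ref{code}, the ball of radius $r$ about $o$ has at most $2^{v+cr+1}$ vertices. As the stabilizer is finite, (A) follows.
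\end{proof}

\begin{proof}[Proof of Corollary 1, given Theorem 1]
Finitely many diagrams use only finitely many letters and relations. A diagram which is reduced over a subpresentation stays reduced over $\mathcal P$, and reduced representatives are unique \cite{GS}. So a finitely generated subgroup of $\mathcal D(\mathcal P,u)$ lies in a diagram group over a finite presentation, and we may assume that $\mathcal P$ is finite.

Let $\ell$ be the maximal length of a side of a relation. Suppose that the edge from $x$ to $y$ changes the word $apb$ into $aqb$. An edge at $y$ whose occurrence is disjoint from the displayed $q$ is opposite, in a square, to an edge at $x$. Its hyperplane is therefore adjacent to $x$. At most $4\ell|\mathcal R|$ occurrences meet $q$, so Lemma \ref{tame} applies. For $T$ it applies with $c=5$, since at most five operations involve the wires just created.

A finite first moment in the word metric of $G$ implies $L<\infty$, so Theorem 1 applies. By Lemma \ref{proj} below, $\Delta$ is the union of the sets $W(y)$ which it contains. These $y$ are exactly the diagrams which are prefixes of $w_n$ for all large $n$.
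\end{proof}

\section{Counting Vertices}

In this chapter we bound the number of vertices which lie below a limit set and have few ways to advance in it. No probability is involved.

\subsection{A particular case}

This section only illustrates the argument. Let $D$ be the set of nodes of an infinite rooted tree, and let $z$ be a finite rooted subtree with $a$ nodes. There can be exponentially many such $z$. Suppose, however, that only $b$ nodes outside $z$ have their parent in $z$. Explore from the root, asking of each node reached whether it belongs to $z$, and looking at its children only if it does. We hear ``yes'' $a$ times and ``no'' $b$ times. So there are at most $\binom{a+b}{b}$ possibilities, which is $e^{o(a)}$ when $b=o(a)$.

In a cubical complex the same count works, and $b$ turns out to be the dimension of a cube.

\subsection{Exits}

Let $(x_m)$ be any sequence of vertices, and let $D$ be the set of hyperplanes which lie in $W(x_m)$ for all large $m$. Every finite subset of $D$ is contained in some $W(x_m)$.

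\begin{lemma}\label{proj}
For every vertex $x$ there is a vertex $y$ with $W(y)=W(x)\cap D$.
\end{lemma}

\begin{proof}
Choose $N$ such that the finite set $W(x)\cap D$ lies in $W(x_m)$ for all $m\geq N$. For each $J\in W(x)\setminus D$, choose $m_J\geq N$ with $J\notin W(x_{m_J})$. Then $W(x)\cap D$ is the intersection of $W(x)$ with the finitely many sets $W(x_{m_J})$. Apply (C2).
\end{proof}

\begin{definition}
Let $W(z)\subseteq D$. An \emph{exit} of $z$ is a hyperplane of $D\setminus W(z)$ which is adjacent to $z$.
\end{definition}

\begin{lemma}\label{cube}
Any finite set of exits of $z$ is dual to the edges at $z$ of a cube.
\end{lemma}

\begin{proof}
These exits all lie in $W(x_m)\setminus W(z)$ for some $m$. Apply (C3).
\end{proof}

\begin{lemma}\label{persist}
Let $W(y)\subseteq W(z)\subseteq D$. An exit $J$ of $y$ which is not in $W(z)$ is an exit of $z$.
\end{lemma}

\begin{proof}
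Let $y'$ be the neighbor of $y$ across $J$, so that $W(y')=W(y)\cup\{J\}$. Choose $m$ with $W(z)\cup\{J\}\subseteq W(x_m)$. By (C2), the median $z'$ of $y',z,x_m$ satisfies $W(z')=W(z)\cup\{J\}$. So $z'$ is a neighbor of $z$ across $J$.
\end{proof}

\begin{proposition}\label{count}
For integers $a,b\geq0$, at most $\binom{a+b}{b}$ vertices $z$ satisfy $W(z)\subseteq D$ and $d(o,z)=a$ and have exactly $b$ exits.
\end{proposition}

\begin{proof}
Consider the code of such a vertex $z$ in $D$. A hyperplane which receives the answer $0$ is an exit of the current vertex and is not in $W(z)$. By Lemma \ref{persist}, it is an exit of $z$. So the code has at most $b$ zeros and at most $a$ ones. By Lemma \ref{code}, the procedure stops at $z$, and by then every exit of $z$ has been asked about. The code therefore has exactly $a$ ones and $b$ zeros, and it determines $z$.
\end{proof}

\section{On the Poisson Boundary}

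Throughout this chapter the action is tame and $L<\infty$. Section 3.1 studies the crossings of hyperplanes, and Section 3.2 gives the main estimate. Theorem 1 is proved in Section 3.3, and Theorem 2 and Corollary 2 in Section 3.4.

\subsection{Crossings}

Put $r_n=|W(x_n)\setminus\Delta|$. The next lemma uses the last-visit argument of Kesten, Spitzer and Whitman for the range of a walk \cite{Sp}.

\begin{lemma}\label{sublinear}
$\E r_n=o(n)$.
\end{lemma}

\begin{proof}
For $k\geq1$ and $j\geq0$, let $R_{k,j}$ count the hyperplanes of $C_k$ which lie in none of $C_{k+1},\dots,C_{k+j}$ but do lie in some later $C_m$. Translating by $w_{k-1}^{-1}$ shows that the law of $R_{k,j}$ does not depend on $k$. Since $C_1$ is finite, $R_{1,j}$ vanishes for large $j$ on every sample path. Also $R_{1,j}\leq|C_1|$, which is integrable. Thus $\E R_{1,j}\to0$.

A hyperplane of $W(x_n)\setminus\Delta$ is crossed both at some step $k\leq n$ and at some step after $n$. Taking the last such $k$, we get $r_n\leq\sum_{k=1}^nR_{k,n-k}$. Hence $\E r_n\leq\sum_{j<n}\E R_{1,j}=o(n)$.
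\end{proof}

The definition of $\Delta$ singles out the side of each hyperplane which contains $o$. To get an equivariant object, let $\Lambda$ be the set of half-spaces, bounded by hyperplanes of $\mathcal J$, which contain $x_n$ for all large $n$. If $\Lambda_k$ denotes the same set for the walk with increments $g_{k+1},g_{k+2},\dots$, then
\begin{equation}\label{equiv}
\Lambda=w_k\Lambda_k.
\end{equation}

\begin{lemma}\label{same}
Each $J\in\mathcal J$ is either almost surely crossed finitely often, or almost surely crossed infinitely often. Consequently $\Delta$ and $\Lambda$ generate the same $\sigma$-algebra, up to null sets.
\end{lemma}

\begin{proof}
Let $U$ be a side of $J$. Then $Z_n=w_n^{-1}U$ is a Markov chain on the orbit $GU$, with kernel
$$p(V,V')=\mu\{g:g^{-1}V=V'\}.$$
We have $x_n\in U$ exactly when $o\in Z_n$.

Suppose that $U$ is a recurrent state. The chain almost surely visits every state accessible from $U$ infinitely often. If these states all contain $o$, or all omit it, then $J$ is never crossed. Otherwise it is crossed infinitely often.

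Suppose that $U$ is transient, and put $\Gamma=\sum_{n\geq0}p^n$. The transpose of $p$ is also a Markov kernel. Stopping the transposed chain at its first visit to $U$ gives $\Gamma(U,V)\leq\Gamma(U,U)<\infty$ for all $V$. Let $\kappa(V)$ be the probability that the boundary of $V$ separates $o$ from $x_1$. Then $\sum_V\kappa(V)\leq2L$, and the expected number of crossings of $J$ is
$$\sum_V\Gamma(U,V)\kappa(V)\leq2L\,\Gamma(U,U)<\infty.$$

Finally, the side of $J$ not containing $o$ belongs to $\Lambda$ exactly when $J\in\Delta$. The other side belongs to $\Lambda$ exactly when $J\notin\Delta$ and $J$ is crossed finitely often. The last condition has probability $0$ or $1$, and $\mathcal J$ is countable.
\end{proof}

\subsection{The entropy estimate}

\begin{proposition}\label{main}
For every $n\geq1$ and $0<t\leq1/2$,
$$\HH(w_n\mid\Delta)\leq2tLn+\Big(K\log\frac1t+2\log K\Big)(\E r_n+1)+3+3\log\big(1+K(Ln+1)\big).$$
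In particular, $\HH(w_n\mid\Delta)=o(n)$.
\end{proposition}

\begin{proof}
By Lemma \ref{proj} there is a vertex $y_n$ with $W(y_n)=W(x_n)\cap\Delta$. It satisfies $d(x_n,y_n)=r_n$. Let $a_n=d(o,y_n)$, and let $b_n$ be the number of exits of $y_n$ in $\Delta$. Since $x_n\in Go$, Lemma \ref{cube} and (B) give
$$b_n\leq K(r_n+1).$$
Also $a_n+r_n=d(o,x_n)$, which has mean at most $Ln$. By \eqref{geom},
$$\HH(a_n,b_n,r_n)\leq3+3\log\big(1+K(Ln+1)\big).$$

Now suppose that $\Delta,a_n,b_n,r_n$ are given. By Proposition \ref{count}, there are at most $\binom{a_n+b_n}{b_n}$ possibilities for $y_n$. If $go$ and $g'o$ are both within $r_n$ of $y_n$, then $d(o,g^{-1}g'o)\leq2r_n$. So by (A), each $y_n$ leaves at most $K^{2r_n+1}$ possibilities for $w_n$. Therefore
$$\HH(w_n\mid\Delta)\leq\HH(a_n,b_n,r_n)+\E\log\binom{a_n+b_n}{b_n}+(2\E r_n+1)\log K.$$
From $\binom{a+b}{b}t^b(1-t)^a\leq1$ and $-\log(1-t)\leq2t$ we get
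$$\log\binom{a+b}{b}\leq2ta+b\log\frac1t.$$
This proves the inequality. By Lemma \ref{sublinear}, $\limsup\HH(w_n\mid\Delta)/n\leq2tL$, and $t$ is arbitrary.
\end{proof}

\subsection{Maximality}

What remains is the conditional entropy criterion of \cite{KV,K00}. We include its proof, to make clear that it needs no assumption on the support of $\mu$.

\begin{proof}[Proof of Theorem 1]
Write $\mathbf I$ for mutual information, and put
$$\alpha_k=(g_1,\dots,g_k),\qquad H_n=\HH(w_n),\qquad \delta=\mathbf I(g_1;\Lambda).$$
The pair $(g_k,\Lambda_{k-1})$ is independent of $\alpha_{k-1}$ and has the law of $(g_1,\Lambda)$. By \eqref{equiv}, it follows that $\mathbf I(g_k;\Lambda\mid\alpha_{k-1})=\delta$. The chain rule gives $\mathbf I(\alpha_n;\Lambda)=n\delta$. Again by \eqref{equiv}, $\Lambda$ and $\alpha_n$ are conditionally independent given $w_n$. So $\mathbf I(w_n;\Lambda)=n\delta$, and by Lemma \ref{same} we have $\HH(w_n\mid\Delta)=H_n-n\delta$. Proposition \ref{main} now forces $\delta=h(\mu)$. Thus
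\begin{equation}\label{defect}
H_n-nh(\mu)=\HH(w_n\mid\Delta),\qquad\HH(\alpha_k\mid\Lambda)=k(H_1-h(\mu)).
\end{equation}

Let $\mathcal T_n=\sigma(w_n,w_{n+1},\dots)$ and $\mathcal T=\bigcap_n\mathcal T_n$. For $n>k$,
$$\HH(\alpha_k\mid\mathcal T)\geq\HH(\alpha_k\mid\mathcal T_n)=\HH(\alpha_k\mid w_n)=kH_1+H_{n-k}-H_n.$$
Since $H_n/n\to h(\mu)$, we have $\liminf_n(H_n-H_{n-k})\leq kh(\mu)$. Hence $\HH(\alpha_k\mid\mathcal T)\geq\HH(\alpha_k\mid\Lambda)$. But $\Lambda$ is $\mathcal T$-measurable, so equality holds. This says that $\alpha_k$ and $\mathcal T$ are conditionally independent given $\Lambda$.

For $B\in\mathcal T$ we therefore have $\PP(B\mid\alpha_k,\Lambda)=\PP(B\mid\Lambda)$. Letting $k\to\infty$ gives $\mathbf 1_B=\PP(B\mid\Lambda)$ almost surely. So $\Lambda$ generates $\mathcal T$, and by Lemma \ref{same} so does $\Delta$. Both are invariant under the time shift of the path $(w_n)$. Hence they also generate the invariant $\sigma$-algebra, which defines the Poisson boundary.
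\end{proof}

\subsection{Symmetric measures}

For a symmetric $\mu$ and a function $u$ on a countable $G$-set $Y$, put
$$\mathcal E_\mu(u)=\frac12\sum_g\mu(g)\sum_{y\in Y}\big(u(g^{-1}y)-u(y)\big)^2.$$
This is the Dirichlet energy of the reversible chain $w_n^{-1}y$.

\begin{proof}[Proof of Theorem 2]
Each $H_n$ is continuous in $\mu$, and $h=\inf_nH_n/n$. So $h$ is upper semicontinuous. For lower semicontinuity we need a version of Lemma \ref{sublinear} which is stable under perturbation.

Let $A=\bigcup_{s\in S}W(so)$. This set is finite, $L\leq|A|$, and $C_k\subseteq w_{k-1}A$. For $0\leq j\leq\infty$ put
$$e_j(\mu)=\sum_{J\in A}\PP\big(w_i^{-1}J\notin A\text{ for all integers }1\leq i\leq j\big).$$
For finite $j$ this is a polynomial in $\mu$, and $e_j$ decreases to $e_\infty$.

A hyperplane counted by $r_n$ lies in $w_kA$ for some $k<n$, and in $w_mA$ for some $m\geq n$. Counting by the last such $k$ gives
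\begin{equation}\label{rn}
\E r_n\leq\sum_{j=0}^{n-1}\big(e_j(\mu)-e_\infty(\mu)\big).
\end{equation}
The number $e_\infty$ is the capacity of $A$ for the chain on $\mathcal J$. By Dirichlet's principle \cite[Chapter 2]{LPbook},
$$e_\infty(\mu)=\inf\{\mathcal E_\mu(u):u\text{ finitely supported on }\mathcal J,\ u|_A=1\}.$$

Let $\mu_i\to\mu$. Since $S$ is finite, $\mu_i\geq(1-\varepsilon_i)\mu$ with $\varepsilon_i\to0$. Hence $e_\infty(\mu_i)\geq(1-\varepsilon_i)e_\infty(\mu)$. Apply \eqref{defect}, Proposition \ref{main} and \eqref{rn} to $\mu_i$, and let $i\to\infty$ with $n$ and $t$ fixed. We obtain
$$\liminf_ih(\mu_i)\geq\frac{H_n(\mu)}n-2t|A|-\frac{c}{n}\Big(\log(n+2)+\sum_{j<n}\big(e_j(\mu)-e_\infty(\mu)\big)\Big),$$
where $c$ depends only on $t$, $K$ and $|A|$. Letting $n\to\infty$ and then $t\to0$ gives $\liminf_ih(\mu_i)\geq h(\mu)$.
\end{proof}

For Corollary 2 we use two classical facts about a function $f$ of finite energy for an irreducible reversible chain \cite{So,ALP}. Call $f$ \emph{approximable} if there are finitely supported functions $u_j$ with $\mathcal E_\mu(f-u_j)\to0$.
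\begin{itemize}
\item If the chain is recurrent, then $f$ is approximable.
\item If the chain is transient, then $f$ converges along it, almost surely and in $L^2$. The harmonic part $f_1$ of the Royden decomposition of $f$ converges to the same limit, in both senses. Moreover, $f$ is approximable exactly when $f_1$ is constant.
\end{itemize}

\begin{proof}[Proof of Corollary 2]
Let $Y$ be the orbit of a half-space bounded by a hyperplane of $\mathcal J$. Define $f(U)=1$ if $o\in U$, and $f(U)=0$ otherwise. This function is non-constant on $Y$, and $\mathcal E_\mu(f)\leq L$. A half-space $U$ belongs to $\Lambda$ exactly when $f(w_n^{-1}U)\to1$. We claim that $\Lambda\cap Y$ is deterministic if and only if $f$ is approximable.

If the chain on $Y$ is recurrent, then $f$ is approximable and $\Lambda\cap Y=\emptyset$ almost surely. Suppose that it is transient. If $f_1$ is constant, then the limit of $f$ is that constant, and $\Lambda\cap Y$ is deterministic. Conversely, suppose that the limit of $f$ along the chain started at some $U$ is almost surely a constant. By irreducibility it is the same constant from every starting point. Since $f_1$ is the expectation of this limit, $f_1$ is constant. This proves the claim.

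By Theorem 1, $\mu$ is Liouville exactly when $f$ is approximable on every such orbit. The quantity $\|u\circ g^{-1}-u\|_2$ is subadditive in $g$. So for any two symmetric generating measures with finite second moment, each energy is bounded by a constant multiple of the other. Approximability therefore does not depend on $\mu$.
\end{proof}

\appendix
\section{A Proper Action Which Misses the Boundary}

We give a metrically proper action satisfying (B) for which $\Delta$ is deterministic, although the Poisson boundary is not trivial.

Let $G=(\Z/2\Z)\wr\Z^3$, with elements $(\varphi,z)$. For each of the six linear forms $\lambda=\pm z_i$ define a tree $T_\lambda$. Its vertices are the pairs $(k,\psi)$, where $k\in\Z$ and $\psi$ is a finitely supported lamp configuration on $\{\lambda<k\}$. The parent of $(k,\psi)$ is $(k-1,\psi|_{\{\lambda<k-1\}})$. The group acts by
$$(\varphi,z)(k,\psi)=\big(k+\lambda(z),\ (\varphi+\psi(\cdot-z))|_{\{\lambda<k+\lambda(z)\}}\big).$$
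Let $X$ be the product of the six trees, based at $(0,0)$ in each factor. It has dimension six, so (B) holds.

Suppose that $(\varphi,z)$ moves $o$ by at most $r$. Then $|\lambda(z)|\leq r$ for each $\lambda$. If $p$ is a lit lamp with $\lambda(p)<\lambda(z)$, the geodesic in $T_\lambda$ from the image of the base vertex back to it must descend to level $\lambda(p)$. So $\lambda(z)-\lambda(p)\leq r$. Only finitely many elements satisfy these conditions, and the action is metrically proper.

Let one step of the walk randomize the current lamp, move to a uniformly chosen neighbor in $\Z^3$, and randomize the lamp there. By transience the lamps stabilize, and the final lamp at the origin is a fair coin. So the boundary is not trivial, as observed in \cite{KV}.

On the other hand, the walk visits infinitely many sites of each set $\{\lambda<k\}$, and infinitely many of their lamps end up lit. Hence, for each vertex $(k,\psi)$, the projection of $w_no$ to $T_\lambda$ eventually stays outside the subtree formed by that vertex and its descendants. Every hyperplane of $X$ thus has a deterministic final side, and $\Delta$ is deterministic.

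\section*{Conclusion}

The two hypotheses of Theorem 1 each suggest a further question.

\medskip

\noindent\emph{Problem 1.} Does Theorem 1 hold under (A) alone?

\medskip

\noindent\emph{Problem 2.} Does the limit set give the Poisson boundary of every finitely supported measure on every subgroup of Thompson's group $V$? Here (B) holds, but (A) can fail.

\begin{thebibliography}{99}

\bibitem{ALP} A. Ancona, R. Lyons and Y. Peres, \emph{Crossing estimates and convergence of Dirichlet functions along random walk and diffusion paths}, Ann. Probab. 27 (1999).

\bibitem{AGS} G. Arzhantseva, V. Guba and M. Sapir, \emph{Metrics on diagram groups and uniform embeddings in a Hilbert space}, Comment. Math. Helv. 81 (2006).

\bibitem{Ch} V. Chepoi, \emph{Graphs of some CAT(0) complexes}, Adv. Appl. Math. 24 (2000).

\bibitem{Er} A. Erschler, \emph{Poisson--Furstenberg boundary of random walks on wreath products and free metabelian groups}, Comment. Math. Helv. 86 (2011).

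\bibitem{EK} A. Erschler and V. Kaimanovich, \emph{Continuity of asymptotic characteristics for random walks on hyperbolic groups}, Funct. Anal. Appl. 47 (2013).

\bibitem{F03} D. Farley, \emph{Finiteness and CAT(0) properties of diagram groups}, Topology 42 (2003).

\bibitem{F05} D. Farley, \emph{Actions of picture groups on CAT(0) cubical complexes}, Geom. Dedicata 110 (2005).

\bibitem{Fe} T. Fern\'os, \emph{The Furstenberg--Poisson boundary and CAT(0) cube complexes}, Ergodic Theory Dynam. Systems 38 (2018).

\bibitem{FLM} T. Fern\'os, J. L\'ecureux and F. Math\'eus, \emph{Random walks and boundaries of CAT(0) cubical complexes}, Comment. Math. Helv. 93 (2018).

\bibitem{FS} J. Frisch and E. Silva, \emph{The Poisson boundary of wreath products}, arXiv preprint (2023).

\bibitem{GKS} M. Gilabert Vio, C. Kravaris and E. Silva, \emph{The Poisson boundary of Thompson's group $T$ is not the circle}, arXiv preprint (2025).

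\bibitem{GS} V. Guba and M. Sapir, \emph{Diagram groups}, Mem. Amer. Math. Soc. 130 (1997), no. 620.

\bibitem{K00} V. Kaimanovich, \emph{The Poisson formula for groups with hyperbolic properties}, Ann. of Math. 152 (2000).

\bibitem{K17} V. Kaimanovich, \emph{Thompson's group $F$ is not Liouville}, in Groups, Graphs and Random Walks, Cambridge University Press, 2017.

\bibitem{KV} V. Kaimanovich and A. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983).

\bibitem{LPbook} R. Lyons and Y. Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.

\bibitem{LP} R. Lyons and Y. Peres, \emph{Poisson boundaries of lamplighter groups: proof of the Kaimanovich--Vershik conjecture}, J. Eur. Math. Soc. 23 (2021).

\bibitem{Mo} C. M\"onch, \emph{The one-point Schreier Poisson boundary of Thompson's group $F$}, arXiv:2606.23896 (2026).

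\bibitem{NS} A. Nevo and M. Sageev, \emph{The Poisson boundary of CAT(0) cube complex groups}, Groups Geom. Dyn. 7 (2013).

\bibitem{NR} G. Niblo and L. Reeves, \emph{The geometry of cube complexes and the complexity of their fundamental groups}, Topology 37 (1998).

\bibitem{Sa} M. Sageev, \emph{Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. 71 (1995).

\bibitem{Si} E. Silva, \emph{Continuity of asymptotic entropy on wreath products}, arXiv preprint (2025).

\bibitem{So} P. Soardi, \emph{Potential Theory on Infinite Networks}, Lecture Notes in Math. 1590, Springer, 1994.

\bibitem{Sp} F. Spitzer, \emph{Principles of Random Walk}, 2nd ed., Springer, 1976.

\end{thebibliography}
\end{document}
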